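\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\cK{{\mathcal K}}
\def\sP{{\mathscr P}}
\def\sQ{{\mathscr Q}}
\def\kak{{\mathfrak e}}
\newcommand{\alt}{\sum\nolimits^{\pm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Cartesian powers of interval exchanges]{On Kakutani equivalence of Cartesian powers of interval exchange transformations}
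\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A20; Secondary: 37A35, 37E05}
\keywords{Kakutani equivalence, loosely Bernoulli, interval exchange transformations, translation flows}

\begin{document}

\begin{abstract}
We prove that the Cartesian square of almost every interval exchange transformation of genus at least two is not loosely Bernoulli. More precisely, Ratner's invariant of its $r$-th Cartesian power equals $r-1$, so no two of its Cartesian powers are Kakutani equivalent. The same holds for almost every translation flow of genus at least two. The proof compares itineraries through Kakutani-Rokhlin towers that have the same total height. It shows that a matching between two orbits of the square nearly determines the relative position of the two coordinates in the towers.
\end{abstract}

\maketitle

\section{Introduction}

Two ergodic measure preserving transformations are \emph{Kakutani equivalent} if they have isomorphic induced transformations. Two ergodic flows are Kakutani equivalent if they have isomorphic cross-sections. A transformation of zero entropy is \emph{loosely Bernoulli}, or \emph{standard}, if it is Kakutani equivalent to an irrational rotation. This notion is due to Feldman \cite{Feldman} and Katok \cite{Katok77}. The class it defines contains the systems of finite rank and is stable under factors, inverse limits and ergodic compact extensions \cite{Katok77,ORW}. By a theorem of Katok and Sataev \cite{KS}, it contains every ergodic interval exchange transformation.

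The class is not stable under Cartesian products. Ornstein, Rudolph and Weiss \cite{ORW} built a rank one transformation whose square is not loosely Bernoulli. Ratner proved that horocycle flows are loosely Bernoulli \cite{Ratner78}, that on compact surfaces their squares are not \cite{Ratner79}, and that their Cartesian powers are pairwise inequivalent \cite{Ratner81}. For the last result she introduced an invariant, denoted here by $\kak$, which is the polynomial growth rate of the number of orbit segments that cannot be matched with one another. It was studied for general unipotent flows by Kanigowski, Vinhage and Wei \cite{KVW}. Other products known not to be loosely Bernoulli involve two Kochergin flows with different exponents \cite{KW} or two suitable staircase transformations \cite{KdlR}. In the opposite direction, weakly mixing systems of zero entropy with loosely Bernoulli square were constructed by Katok and by Gerber (see \cite{Gerber}), and smooth ones in \cite{GK,Trujillo}.

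For interval exchange transformations the corresponding problem has, as far as we know, remained open. Outside the rotation class, almost every interval exchange $T$ is weakly mixing \cite{AF}. Thus $T\times T$ is ergodic and has zero entropy, and one asks whether the theorem of Katok and Sataev extends to it. The arguments of \cite{Ratner79,KW,KdlR} exploit shearing, which prevents two orbits that have separated from being close again for a long time. Interval exchanges behave differently. They are never mixing \cite{Katok80}, and almost all of them are rigid and of rank one \cite{Veech84}. If $n$ is a rigidity time, the orbits of $(x,x')$ and $(x,T^nx')$ separate infinitely often and still are close most of the time.

In this paper we solve the problem for typical interval exchanges of genus at least two. We write $T^{\times r}$ for the $r$-th Cartesian power of $T$, endowed with the product measure.

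\begin{thmintro}\label{thm:A}
Let $\pi$ be an irreducible permutation of genus $g\geq 2$. For Lebesgue almost every length vector $\lambda$, the interval exchange transformation $T$ given by $(\pi,\lambda)$ satisfies
\[
\kak(T^{\times r})=r-1\qquad\text{for every } r\geq 1 .
\]
In particular, $T\times T$ is not loosely Bernoulli, and no two distinct Cartesian powers of $T$ are Kakutani equivalent.
\end{thmintro}

A time change of a flow does not induce a time change of its square, so the case of flows requires a separate statement. The set of length vectors in it does not depend on the roof.

\begin{thmintro}\label{thm:B}
Let $\pi$ be as above. For almost every $\lambda$, every weakly mixing special flow $\varphi$ over $T$ whose roof is constant on each exchanged interval satisfies $\kak(\varphi^{\times r})=r-1$ for all $r\geq1$. In particular, this holds for the vertical flow of Masur-Veech almost every translation surface in any stratum of genus at least two.
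\end{thmintro}

Part of our argument resembles an idea of Donoso, Maass and Radi\'c \cite{DMR}. They compute partial rigidity rates by recording orbit segments as words in the alphabet of Kakutani-Rokhlin towers, and by grouping the complete words that have the same total height. This turns recurrence into a question about the ways of writing a number as a combination of tower heights. They observe that equal abelianizations give equal heights \cite[Section 3]{DMR}. We use no theorem of \cite{DMR}, but a similar question arises for matchings. Between two matched times, two orbits of $T\times T$ read four words, of which the first two have the same height, as do the last two. We prove an approximate converse of the observation above for such words.

More precisely, we attach to four points a \emph{phase} in a torus of dimension $2g$ and expand it in the numeration system given by the towers. At matched times the first digits of the phase vanish. The proof then alternates between two facts.
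\begin{enumerate}[label=\roman*)]
\item If the phase has few nonzero digits up to level $J$ at two matched times, not too far apart, then the equality of heights forces the abelianizations of the four words to nearly cancel (Proposition~\ref{prop:cancel}).
\item If they nearly cancel at a set of times that is dense enough at the scale of level $j$, then the phase is close to zero at level $j$ (Proposition~\ref{prop:recover}).
\end{enumerate}
Together, they carry the scarcity of nonzero digits from level $J$ to level $(1+c)J$, with a summable loss in the proportion of matched times. At the last level this leaves very few possibilities for the four points.

Several of the tools are adapted from earlier work. The map into the torus is a non-stationary version of constructions of Rauzy \cite{Rauzy} and Fathi \cite{Fathi}, and its increments along orbits are the cocycles of Bufetov \cite{Bufetov}. The counting of expansions is an argument of Erd\H{o}s-Kahane type, as used for translation flows by Bufetov and Solomyak \cite{BS}. Lemma~\ref{lem:holes} is a form of the classical estimate for the Marcinkiewicz integral \cite[Chapter I]{Stein}.

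\textbf{Organization.} Section~\ref{sec:prelim} collects the background on Ratner's invariant and on renormalization. In Section~\ref{sec:phase} we define the phase and show how to recover it from its increments. Section~\ref{sec:words} deals with words of the same height. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:matchings}, and Section~\ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for Euclidean and operator norms, and $|E|$ for the Lebesgue measure of a set $E\subseteq\R$. For four elements of an abelian group we put
\[
\alt a_i=a_1-a_2-a_3+a_4 .
\]

\subsection{Kakutani equivalence and Ratner's invariant}
Let $\varphi=(\varphi_t)_{t\in\R}$ be a measure preserving flow on a standard probability space, and let $\sQ$ be a finite partition. Two points $\xi,\xi'$ are \emph{$(\varepsilon,\sQ,N)$-matchable} if there are sets $D,D'\subseteq[0,N]$ of measure larger than $(1-\varepsilon)N$ and an increasing absolutely continuous bijection $\psi\colon D\to D'$, with $|\psi'-1|<\varepsilon$, such that $\varphi_t\xi$ and $\varphi_{\psi(t)}\xi'$ lie in the same atom of $\sQ$ for every $t\in D$. The map $\psi$ is called a \emph{matching}. It multiplies the measure of each subset of $D$ by a factor between $1-\varepsilon$ and $1+\varepsilon$.

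An \emph{$(\varepsilon,\sQ,N)$-ball} is the set of points that are matchable with a given point. For small $\varepsilon$, composing matchings shows that any two points of such a ball are $(5\varepsilon,\sQ,N)$-matchable. Let $\cK_N(\varepsilon,\sQ)$ be the least number of balls whose union has measure larger than $1-\varepsilon$, and set
\[
\kak(\varphi,\sQ)=\lim_{\varepsilon\to0}\liminf_{N\to\infty}\frac{\log \cK_N(\varepsilon,\sQ)}{\log N},\qquad \kak(\varphi)=\sup_{\sQ}\kak(\varphi,\sQ).
\]

\begin{theorem}[{\cite{Ratner81}, see also \cite{KVW}}]\label{thm:ratner}
Kakutani equivalent ergodic flows have the same value of $\kak$. If $\varphi$ is ergodic and $(\sQ_\ell)$ is an increasing sequence of finite partitions generating the $\sigma$-algebra, then $\kak(\varphi)=\sup_\ell\kak(\varphi,\sQ_\ell)$.
\end{theorem}

For an ergodic transformation, $\kak$ denotes the invariant of its suspension with roof $1$. It is again a Kakutani invariant. It vanishes for irrational rotations, and hence for all loosely Bernoulli transformations of zero entropy.

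\subsection{Interval exchange transformations and special flows}
We refer to \cite{Viana} for the basic theory. Fix an irreducible permutation $\pi$ on $d$ letters, and let $\Omega$ be its antisymmetric intersection matrix. The rational subspace $H=\Omega(\R^d)$ has dimension $2g$, where $g$ is the \emph{genus}, and $H^\perp=\ker\Omega$. We always assume that $g\geq2$.

Let $\Delta$ be the simplex of positive vectors whose coordinates add up to $1$. For $\lambda\in\Delta$, the map $T=T_\lambda$ of $I=[0,1)$ rearranges $d$ intervals $I_a$ of lengths $\lambda_a$ according to $\pi$. The \emph{visit vector} $S_n(x)\in\Z^d$ is given by
\[
S_n(x)_a=\#\{0\leq i<n: T^ix\in I_a\}.
\]
It is the abelianization of the word read by $x$ in $n$ steps. For almost every $\lambda$ the map $T$ is uniquely ergodic \cite{Masur,Veech82}, and $S_n(x)=n\lambda+o(n)$ uniformly in $x$.

For a positive vector $\rho\in\R^d$, let $\varphi^\rho$ be the special flow on
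\[
X^\rho=\{(x,s): x\in I_a,\ 0\leq s<\rho_a \text{ for some letter } a\}.
\]
We call $x$ the \emph{base point} of $(x,s)$. After a linear change of time we may assume that $\ip{\rho}{\lambda}=1$, and we call such a $\rho$ a \emph{roof}. If an orbit segment of duration $t$ starts with base point $x$ and crosses the roof $n$ times, then
\begin{equation}\label{eq:time}
|\ip{\rho}{S_n(x)}-t|\leq\|\rho\|,\qquad\text{and}\qquad n=t+o(t)\ \text{ uniformly as } t\to\infty .
\end{equation}

\begin{theorem}[{\cite{AF}}]\label{thm:AF}
For almost every $\lambda$, the map $T_\lambda$ is weakly mixing. For almost every $\lambda$ and almost every positive $h\in H$, the special flow $\varphi^h$ over $T_\lambda$ is weakly mixing.
\end{theorem}

\subsection{Renormalization}
We use the following standard form of Rauzy-Veech induction. Up to a null set, $\Delta$ is covered by countably many open sets $\Delta_Y$. Each comes with an invertible ergodic probability preserving system $(Y,\PP,\cR)$ and a map $A\colon Y\to SL_d(\Z)$ with nonnegative entries, which have the following properties.
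\begin{itemize}
\item[(R1)] $Y$ consists of the pairs $y=(\lambda,\tau)$ such that $\lambda\in\Delta_Y$, $\tau$ lies in a fixed open cone of $\R^d$, and $h=h(y)=-\Omega\tau$ satisfies $\ip{h}{\lambda}=1$. The set $Y$ is bounded, and the coordinates of $\lambda$ and $h$ are bounded below by a positive constant. The measure $\PP(B)$ is proportional to the Lebesgue measure of $\{(\lambda,t\tau):(\lambda,\tau)\in B,\ 0<t\leq1\}$.
\item[(R2)] There is a function $L$ on $Y$ with $\inf L>1$ such that, if $\cR y=(\lambda',\tau')$, then $\lambda'=L(y)A(y)^{-1}\lambda$ and $h(\cR y)=A(y)^{\top}h(y)/L(y)$. The map induced by $T_\lambda$ on $[0,1/L(y))$ is a rescaled copy of $T_{\lambda'}$, and the columns of $A(y)$ are the visit vectors of its $d$ intervals up to their return.
\item[(R3)] The matrices $A(\cR^jy)$, $j\geq0$, depend only on $\lambda$. They preserve $H^\perp$.
\item[(R4)] The function $\log\|A\|$ is integrable. The cocycle $A^\top$ has zero Lyapunov exponents on $\R^d/H$. On $H$ its exponents are $\pm\theta_1,\dots,\pm\theta_g$, with $\theta_1>\theta_2\geq\dots\geq\theta_g>0$.
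\end{itemize}

To obtain these systems, take two loops $\gamma_-,\gamma_+$ at $\pi$ in the Rauzy diagram, with positive matrices, such that the last arrow of $\gamma_-$ and the first arrow of $\gamma_+$ have different types. Let $Y$ be the set of normalized zippered rectangles whose backward path ends with $\gamma_-$ and whose forward path begins with $\gamma_+$, and let $\cR$ be the first return map to $Y$. Almost every forward path from $\pi$ begins with a positive loop. Properties (R1)--(R3) follow from Veech's construction \cite{Veech82,Viana}; note that the return times to $Y$ are determined by $\gamma_-$ and the forward path. Since $\cR$ is induced from the natural extension of the Zorich map, ergodicity, integrability and the form of the spectrum follow from \cite{Veech86,Zorich}. The inequality $\theta_g>0$ is Forni's theorem \cite{Forni}.

We fix one such $Y$. By Fubini's theorem it suffices to prove our results for the first coordinate $\lambda$ of $\PP$-almost every $y$. For $j\in\Z$ define $A_j=A_j(y)$ and $L_j=L_j(y)$ by $A_1=A$, $L_1=L$ and
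\[
A_{j+i}(y)=A_j(y)A_i(\cR^jy),\qquad L_{j+i}(y)=L_j(y)L_i(\cR^jy).
\]
Then $A_j^\top h=L_jh(\cR^jy)$, and $L_j=e^{\theta_1j+o(j)}$ as $j\to+\infty$.

The Oseledets theorem gives an equivariant splitting $\R^d=E^+\oplus H^\perp\oplus E^-$ with $\dim E^\pm=g$. Let $\Pi^+,\Pi^0,\Pi^-$ be the corresponding projections at $y$. For almost every $y$ and every $\epsilon>0$ there is $C$ such that, for all $i,j\in\Z$,
\begin{equation}\label{eq:oseledets}
\begin{aligned}
\|A_j^{-1}\Pi^+A_i\|&\leq Ce^{-\theta_g(j-i)+\epsilon(|i|+|j|)} &&\text{if } i\leq j,\\
\|A_j^{-1}\Pi^-A_i\|&\leq Ce^{-\theta_g(i-j)+\epsilon(|i|+|j|)} &&\text{if } i\geq j,\\
\|\Pi^0A_i\|+\|A(\cR^iy)\|&\leq Ce^{\epsilon|i|}.
\end{aligned}
\end{equation}
The vectors $v$ for which $A_j^\top v$ grows with exponent at most $\theta_2$ form a hyperplane. Since $\ip{v}{\lambda}=\ip{A_j^\top v}{A_j^{-1}\lambda}$ and $\|A_j^{-1}\lambda\|\leq1/L_j$, this hyperplane is $\lambda^\perp$. Thus, for every $v\in\R^d$,
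\begin{equation}\label{eq:direction}
\big\|L_j^{-1}A_j^\top v-\ip{v}{\lambda}\,h(\cR^jy)\big\|\leq e^{-(\theta_1-\theta_2)j+o(j)}\qquad\text{as } j\to+\infty .
\end{equation}
From now on, constants and $o(\cdot)$ terms may depend on $y$ and on the roof, but never on points of $I$.

\subsection{Kakutani-Rokhlin partitions}
For $j\geq0$, inducing $T$ on $[0,1/L_j)$ gives a partition $\sP^{(j)}$ of $I$ into the floors of $d$ towers, the \emph{towers of level $j$}. By (R1) and (R2), there is $c_0>0$, depending only on $Y$, such that each of them has between $c_0L_j$ and $L_j/c_0$ floors. Let $P_j(x)$ be the visit vector from the bottom of the tower up to $x$. That is, $P_j(x)=S_n(T^{-n}x)$ for the least $n\geq0$ such that $T^{-n}x\in[0,1/L_j)$. Counting the towers that an orbit completes gives
\begin{equation}\label{eq:decomp}
S_n(x)=P_j(T^nx)-P_j(x)+A_jw,\qquad w\in\Z^d,\quad\|w\|\leq\lceil n/(c_0L_j)\rceil .
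\end{equation}

Write $X_y=X^{h(y)}$. By (R2) there is an area preserving bijection $\iota_y\colon X_y\to X_{\cR y}$ that conjugates the flow at time $L(y)t$ to the flow at time $t$. Composing these maps or their inverses gives $\iota_j\colon X_y\to X_{\cR^jy}$ for all $j\in\Z$. For $\xi=(x,s)\in X_y$ put $p(y,\xi)=P_1(x)$, and define the \emph{prefix vectors}
\[
p_j(\xi)=p(\cR^jy,\iota_j\xi)\in\Z^d,\qquad j\in\Z .
\]
They satisfy $\|p_j\|\leq\|A(\cR^jy)\|$. For $j\geq0$ they depend only on $x$. For $j<0$ they depend only on $s$ and on the letter $a$ such that $x\in I_a$, because the rectangles of level $j$ cut the rectangle over $I_a$ into horizontal strips. The heights of these strips tend to $0$ as $j\to-\infty$. Therefore
\begin{equation}\label{eq:prefix}
P_J(x)=\sum_{0\leq j<J}A_jp_j(x),\qquad s=\sum_{j<0}\ip{h}{A_jp_j(\xi)} .
\end{equation}
The first identity and \eqref{eq:oseledets} give
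\begin{equation}\label{eq:prefixbound}
\|A_J^{-1}\Pi^+P_J(x)\|+\|(1-\Pi^+)P_J(x)\|\leq e^{o(J)} .
\end{equation}

\section{The phase of four points}\label{sec:phase}

In this section we map the orbits of $T$ into a torus, in such a way that their increments are the expanding parts of the visit vectors. We then prove that, for a typical pair of orbits, the increments of the difference determine the difference itself, up to a finite ambiguity.

\subsection{A map into the torus}
Let $V=\R^d/H^\perp$, with the quotient norm $|\cdot|$. The image $\Lambda$ of $\Z^d$ is a lattice in $V$, and we set $\T=V/\Lambda$. The matrices $A_j$ act on $V$ and on $\T$ by automorphisms. The projections $\Pi^\pm$ vanish on $H^\perp$, so they are also defined on $V$. For $v$ in $\R^d$ or in $V$ we put $|v|_j=|A_j^{-1}v|$. For $z\in\T$, we let $|z|$ and $|z|_j$ be the minima of the corresponding norms over the lifts of $z$.

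For $\xi\in X_y$ with base point $x$, and for $J\geq0$, define
\[
\Phi(\xi)=\sum_{j<0}\Pi^+A_jp_j(\xi)\in E^+,\qquad f_J(x)=-\sum_{j\geq J}\Pi^-A_jp_j(x)\in E^- .
\]
By \eqref{eq:oseledets} both series converge uniformly and define bounded functions. Reducing to $\T$, we set
\[
F(x)=f_0(x),\qquad F_y(\xi)=F(x)+\Phi(\xi).
\]

\begin{lemma}\label{lem:F}
For almost every $y$, the following identities hold in $\T$.
\begin{enumerate}
\item $F_y=A_jF_{\cR^jy}\circ\iota_j$ for every $j\geq 0$.
\item $F(T^nx)=F(x)+\Pi^+S_n(x)$ for every $n\geq0$.
\item $F(x)=\Pi^+P_J(x)+f_J(x)$ for every $J\geq 0$.
\end{enumerate}
Moreover, $|f_J(x)|_j\leq e^{-\theta_g(J-j)+o(J)}$ uniformly for $0\leq j\leq J$.
\end{lemma}

\begin{proof}
For $v\in\Z^d$ we have $\Pi^+v=-\Pi^-v$ in $\T$. By equivariance of the projections, $A_1F_{\cR y}\circ\iota_1-F_y=\Pi^+p_0+\Pi^-p_0=0$, which gives (1). Applying $\Pi^-$ to \eqref{eq:decomp} and letting $j\to\infty$, we get $\Pi^-S_n(x)=f_0(x)-f_0(T^nx)$, which gives (2). By \eqref{eq:prefix}, $f_0=-\Pi^-P_J+f_J$, which gives (3). The last estimate follows by summing the second line of \eqref{eq:oseledets}.
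\end{proof}

The characters of $\T$ are $\chi_k(z)=\exp(2\pi\mathrm i\ip{k}{z})$, with $k\in\Lambda^*=\Z^d\cap H$. Let $\nu_y$ be the image under $F_y$ of the area measure of $X_y$, and write $\widehat\nu_y(k)=\int\chi_k\,d\nu_y$. Let $\Gamma_y$ be the subgroup of $\Lambda^*$ generated by the vectors $k$ such that $\widehat\nu_y(k)\neq0$.

\begin{proposition}\label{prop:index}
There is an integer $q\geq1$ such that $\Gamma_y$ has index $q$ in $\Lambda^*$ for almost every $y$.
\end{proposition}

\begin{proof}
We first show that $\Gamma_y\neq\{0\}$. For $v\in E^-$, the quantity $\ip{h}{v}=L_j\ip{h(\cR^jy)}{A_j^{-1}v}$ tends to $0$ as $j\to-\infty$. So $h$ vanishes on $E^-\oplus H^\perp$, and \eqref{eq:prefix} gives $\ip{h}{\Phi(x,s)}=s$. Now $\Phi(x,s)$ depends only on $s$ and on the letter of $x$. Hence the image of $\Phi$ is a finite union of Borel graphs, and it meets each hyperplane $\{v\in E^+:\ip{h}{v}=s\}$ in at most $d$ points. These hyperplanes have dimension $g-1\geq1$, so the image of $\Phi$ is a null subset of $E^+$. It follows that $\Phi(X_y)+E^-$ is null in $E^+\oplus E^-\cong V$. Thus $\nu_y$ is not the Haar measure, and $\Gamma_y\neq\{0\}$.

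By Lemma~\ref{lem:F}(1), $\Gamma_{\cR y}=A(y)^\top\Gamma_y$. Let $H_y$ be the real span of $\Gamma_y$ and take $k\in\Gamma_y\setminus\{0\}$. For almost every $y$ the coordinates of $\lambda$ are rationally independent, so $\ip{k}{\lambda}\neq0$. Then \eqref{eq:direction} shows that $\dist(h(\cR^jy),H_{\cR^jy})\to0$. By Poincar\'e recurrence, $h(y)\in H_y$ almost surely. On the other hand, by (R1), almost surely $h(y)$ lies in no proper rational subspace of $H$. So $H_y=H$, and $\Gamma_y$ has finite index. The index is $\cR$-invariant and therefore constant.
\end{proof}

\begin{definition}
The \emph{phase} of $x_1,x_2,x_3,x_4\in I$ is
\[
Z(x_1,x_2,x_3,x_4)=q\alt F(x_i)\in\T .
\]
\end{definition}

\subsection{Recovering the phase from visit vectors}
By weak mixing, $F_y(\varphi^h_s\xi_1)-F_y(\varphi^h_s\xi_2)$ is typically distributed according to the measure with Fourier coefficients $|\widehat\nu_y(k)|^2$. By Proposition~\ref{prop:index}, a translation that preserves this measure has order dividing $q$. The next statement is a version of this argument on a bounded time interval of each level.

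\begin{proposition}\label{prop:recover}
For almost every $y$ and all $\beta,\omega>0$, there exist $K\geq1$, $\kappa\in(0,1)$, $j_0\in\N$, a measurable set $\Sigma\subseteq I^2$ of measure larger than $1-\beta$, and for each pair in $\Sigma$ a set of \emph{exceptional levels}, with the following properties.
\begin{enumerate}
\item For every $J\geq j_0$, each pair in $\Sigma$ has at most $\beta J$ exceptional levels in $[0,J)$.
\item Let $(x_1,x_2),(x_3,x_4)\in\Sigma$, and let $j\geq j_0$ be exceptional for neither pair. Suppose that for every $s\in[0,KL_j]$ there are integers $n_1,\dots,n_4\geq0$ such that
\[
|n_i-s|\leq\kappa L_j\quad(1\leq i\leq4)\qquad\text{and}\qquad\Big|\Pi^+\alt S_{n_i}(x_i)\Big|_j\leq\kappa .
\]
Then $|Z(x_1,x_2,x_3,x_4)|_j\leq\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widehat Y=\{(y,\xi_1,\xi_2):\xi_1,\xi_2\in X_y\}$, with $\PP$ on the base and the product of the area measures on the fibres. The map $\widehat\cR(y,\xi_1,\xi_2)=(\cR y,\iota_y\xi_1,\iota_y\xi_2)$ preserves this probability measure. Fix an integer $m\geq1$. We choose $M\geq1$, $l\in\N$, $\kappa>0$ and $K\geq1$, in this order, so that each of the following conditions fails on a subset of $\widehat Y$ of measure at most $2^{-m}$. Here $\alpha=1/(100M^3)$, and we also require $\kappa\leq\alpha$.
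\begin{enumerate}[label=(\alph*)]
\item If $z\in\T$ satisfies $|\chi_k(z)-1|\leq1/M$ for all $k\in\Lambda^*$ with $\|k\|\leq M$ and $|\widehat\nu_y(k)|^2\geq1/M$, then $|qz|\leq1/m$.
\item $\sum_{i\leq-l}\|\Pi^+A_i(y)\|\,\|A(\cR^iy)\|\leq\alpha$.
\item $2\kappa\leq c_0L_{-l}(y)$.
\item For all $k\in\Lambda^*$ with $\|k\|\leq M$,
\[
\Big|\frac1K\int_0^K\chi_k\big(F_y(\varphi^h_s\xi_1)-F_y(\varphi^h_s\xi_2)\big)\,ds-|\widehat\nu_y(k)|^2\Big|\leq\alpha .
\]
\end{enumerate}
These choices are possible. As $M\to\infty$, the compact sets of points $z$ described in (a) decrease to the annihilator of $\Gamma_y$, on which $qz=0$. The series in (b) converges by \eqref{eq:oseledets}. Condition (d) holds for large $K$ by the ergodic theorem for $\varphi^h\times\varphi^h$, which is ergodic by Theorem~\ref{thm:AF}.

Let $b_m$ be the limiting frequency with which the forward $\widehat\cR$-orbit of a point violates one of (a)--(d). By the ergodic theorem $\int b_m\leq4\cdot2^{-m}$, so $b_m\to0$ almost everywhere. Hence, for almost every $y$, we can fix heights $s_1,s_2\in[0,\min_ah_a)$ such that $b_m(y,(x,s_1),(x',s_2))\to0$ for almost every $(x,x')\in I^2$. Given $\beta$ and $\omega$, choose $m\geq1/\omega$ such that $b_m<\beta$ on a set of pairs of measure larger than $1-\beta/2$. Declare $j$ exceptional for $(x,x')$ if $\widehat\cR^j(y,(x,s_1),(x',s_2))$ violates one of (a)--(d). For $j_0$ large, property (1) holds on a set $\Sigma$ of measure larger than $1-\beta$.

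We prove (2), increasing $j_0\geq l$ when needed. Let $x\in I$ and $0\leq n\leq2\kappa L_j$. Condition (c) at $\cR^jy$ gives $n\leq c_0L_{j-l}$. So \eqref{eq:decomp} holds at level $j-l$ with $\|w\|\leq1$. By \eqref{eq:prefix} and condition (b) at $\cR^jy$,
\begin{equation}\label{eq:continuity}
|\Pi^+S_n(x)|_j\leq2\alpha .
\end{equation}

Let $\xi_1,\dots,\xi_4\in X_y$ be the points over $x_1,\dots,x_4$ at heights $s_1,s_2,s_1,s_2$. Take $s\in[0,KL_j]$, and let $n_i'$ be the number of times the orbit of $\xi_i$ under $\varphi^h$ crosses the roof up to time $s$. For $j$ large, \eqref{eq:time} gives $|n_i'-s|\leq\kappa L_j$, so $|n_i'-n_i|\leq2\kappa L_j$. For $j$ large we also have $|\Phi|_j\leq\alpha$ everywhere, since $\Phi$ is bounded and takes values in $E^+$. By Lemma~\ref{lem:F}(2),
\[
F_y(\varphi^h_s\xi_i)=F(x_i)+\Pi^+S_{n_i'}(x_i)+\Phi(\varphi^h_s\xi_i).
\]
The hypothesis and \eqref{eq:continuity} now yield
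\[
\Big|\alt F_y(\varphi^h_s\xi_i)-\alt F(x_i)\Big|_j\leq\kappa+4(2\alpha+\alpha)\leq13\alpha .
\]

Put $z=A_j^{-1}\alt F(x_i)$ and $G_i(s)=A_j^{-1}F_y(\varphi^h_s\xi_i)$. For $\|k\|\leq M$ we obtain
\[
\big|\chi_k(G_1(s)-G_2(s))-\chi_k(z)\,\chi_k(G_3(s)-G_4(s))\big|\leq91M\alpha .
\]
By Lemma~\ref{lem:F}(1), the averages over $s\in[0,KL_j]$ of $\chi_k(G_1-G_2)$ and of $\chi_k(G_3-G_4)$ are those that appear in (d) at $\widehat\cR^j(y,\xi_1,\xi_2)$ and at $\widehat\cR^j(y,\xi_3,\xi_4)$. Therefore
\[
|\widehat\nu_{\cR^jy}(k)|^2\,|\chi_k(z)-1|\leq91M\alpha+2\alpha\leq M^{-2}.
\]
Condition (a) at $\cR^jy$ gives $|qz|\leq1/m\leq\omega$, as required.
\end{proof}

\begin{remark}
The assumption $g\geq2$ is essential in this section. In genus one the hyperplanes in the proof of Proposition~\ref{prop:index} are points, and the flow $\varphi^h$ is not weakly mixing.
\end{remark}

\section{Words with the same height}\label{sec:words}

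Many different visit vectors have the same height. We show here that this ambiguity almost disappears when the phases at both ends of four words have few nonzero digits.

\subsection{Digits and sparse phases}
For $z\in\T$ and $j\geq0$, let $z_j\in V$ be a shortest lift of $A_j^{-1}z$, chosen measurably. Thus $|z_j|=|z|_j\leq d$. The \emph{$j$-th digit} of $z$ is
\[
v_j(z)=A(\cR^jy)z_{j+1}-z_j\in\Lambda .
\]
It satisfies $|v_j(z)|\leq2d\|A(\cR^jy)\|$, and for $0\leq n\leq J$ we have
\begin{equation}\label{eq:expansion}
A_Jz_J=A_nz_n+\sum_{n\leq j<J}A_jv_j(z).
\end{equation}
If $\omega_0$ is the length of a shortest nonzero vector of $\Lambda$, then
\begin{equation}\label{eq:zerodigit}
\|A(\cR^jy)\|\,|z|_{j+1}+|z|_j<\omega_0\quad\Longrightarrow\quad v_j(z)=0 .
\end{equation}
A finite string $(v_0,v_1,\dots)$ of vectors of $\Lambda$ is \emph{admissible for $y$} if $|v_j|\leq2d\|A(\cR^jy)\|$ for every $j$.

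\begin{lemma}\label{lem:count}
For every $\eta>0$ there is $\delta>0$ such that, for almost every $y$ and all large $J$, at most $e^{\eta J}$ admissible strings of length $J$ have at most $\delta J$ nonzero entries.
\end{lemma}

\begin{proof}
The function $b(y)=\log\#\{v\in\Lambda:|v|\leq2d\|A(y)\|\}$ is integrable by (R4). Choose $M$ such that $\int_{\{b>M\}}b\,d\PP<\eta/3$. By the ergodic theorem, for large $J$ the number of admissible strings supported on a given set of at most $\delta J$ places is at most $e^{\delta MJ+\eta J/3}$. If $\delta$ is small, then $\delta M\leq\eta/3$ and there are at most $e^{\eta J/3}$ such sets.
\end{proof}

In the rest of the paper, $\eta>0$ is a rational number such that
\begin{equation}\label{eq:eta}
(d+5)\eta<\tfrac14\min(\theta_1-\theta_2,\theta_g),
\end{equation}
and $\delta$ is given by Lemma~\ref{lem:count}.

\begin{definition}
A point $z\in\T$ is \emph{$J$-sparse} if at most $\delta J$ of the digits $v_0(z),\dots,v_{J-1}(z)$ are nonzero.
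\end{definition}

Put $n=\lfloor J/2\rfloor$. For $y'\in Y$, let $\cW_J(y')\subseteq\Lambda$ be the set of vectors
\[
\sum_{0\leq j<J-n}A_j(y')(v'_j-v_j)+A_{J-n}(y')w,
\]
where $(v_j)$ and $(v_j')$ are admissible for $y'$, each with at most $\delta J$ nonzero entries, and $w\in\Lambda$ satisfies $|w|\leq e^{\eta J}$. The next lemma says that these vectors do not give approximate relations between the heights of the towers.

\begin{lemma}\label{lem:dioph}
For almost every $y$, all large $J$ and all $W\in\cW_J(\cR^ny)$,
\[
|\ip{h(\cR^ny)}{W}|\geq e^{-(d+4)\eta J}|W| .
\]
\end{lemma}

\begin{proof}
Let $B_J$ be the set of $y'\in Y$ such that $\#\cW_J(y')\leq e^{(d+3)\eta J}$ and some $W\in\cW_J(y')$ satisfies $|\ip{h(y')}{W}|<e^{-(d+4)\eta J}|W|$. By (R3), $\cW_J(y')$ depends only on the first coordinate of $y'$. The map $\Omega$ is injective on $V$. So, for $W\neq0$, the inequality $|\ip{\Omega\tau}{W}|<e^{-(d+4)\eta J}|W|$ confines $\tau$, and also $t\tau$ for $0<t\leq1$, to a slab of width $O(e^{-(d+4)\eta J})$. By (R1) and Fubini's theorem, $\PP(B_J)=O(e^{-\eta J})$.

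Since $\PP$ is invariant, the Borel-Cantelli lemma shows that $\cR^{\lfloor J/2\rfloor}y\notin B_J$ for almost every $y$ and all large $J$. Finally, a string that is admissible for $\cR^ny$ becomes admissible for $y$ when $n$ zeros are placed before it. So Lemma~\ref{lem:count} gives $\#\cW_J(\cR^ny)\leq Ce^{(d+2)\eta J}\leq e^{(d+3)\eta J}$ for large $J$, and the conclusion follows.
\end{proof}

From now on we fix $y$ for which all the preceding almost sure statements hold, for all rational $\eta$ satisfying \eqref{eq:eta}. We then fix an arbitrary roof $\rho$. It need not be equal to $h(y)$, nor belong to $H$.

\subsection{From heights to abelianizations}

\begin{definition}
Consider four orbit segments, given by points $x_i\in I$ and lengths $n_i\geq0$, and put $U=\alt S_{n_i}(x_i)$. The segments are \emph{$J$-balanced} if
\[
\max_in_i\leq e^{(\theta_1+\eta/2)J}\qquad\text{and}\qquad|\ip{\rho}{U}|\leq4\|\rho\| .
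\]
Their \emph{initial phase} is $Z(x_1,\dots,x_4)$ and their \emph{final phase} is $Z(T^{n_1}x_1,\dots,T^{n_4}x_4)$.
\end{definition}

For $J$-balanced segments, \eqref{eq:decomp} holds at level $J$ with $\|w\|\leq e^{\eta J/2+o(J)}$. By \eqref{eq:oseledets} and \eqref{eq:prefixbound}, both $|\Pi^+U|_J$ and $\|(1-\Pi^+)U\|$ are then at most $e^{\eta J/2+o(J)}$. Consequently,
\begin{equation}\label{eq:balanced}
|\Pi^+U|_J+|\ip{\rho}{\Pi^+U}|\leq e^{\eta J/2+o(J)} .
\end{equation}

\begin{proposition}\label{prop:cancel}
Let $J$ be large enough. If four segments are $J$-balanced and their initial and final phases are $J$-sparse, then
\[
|\Pi^+U|_j\leq e^{-\theta_gJ/4}\qquad\text{for all } J\leq j\leq2J .
\]
\end{proposition}

\begin{proof}
Let $z$ and $z'$ be the initial and final phases. Put $u=q\Pi^+U$, $n=\lfloor J/2\rfloor$ and $h'=h(\cR^ny)$. By Lemma~\ref{lem:F}(2), $z'-z=u$ in $\T$. So $w=A_J^{-1}u-(z'_J-z_J)$ belongs to $\Lambda$, and $|w|\leq e^{\eta J}$ by \eqref{eq:balanced}. Applying \eqref{eq:expansion} to $z$ and $z'$, we get in $V$
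\begin{equation}\label{eq:W}
A_n^{-1}u=z'_n-z_n+W,\qquad\text{with } W\in\cW_J(\cR^ny).
\end{equation}

For $j\geq n$, the operator $A_j^{-1}\Pi^+A_n$ vanishes on $H^\perp$ and sends $A_n^{-1}u$ to $A_j^{-1}u$. Hence, by \eqref{eq:oseledets},
\begin{equation}\label{eq:contract}
\|A_j^{-1}u\|\leq e^{-\theta_g(j-n)+o(J)}|u|_n\qquad\text{for } n\leq j\leq2J .
\end{equation}
We have $\ip{L_n^{-1}A_n^\top\rho}{A_n^{-1}u}=\ip{\rho}{u}/L_n$, and this has modulus at most $1$ by \eqref{eq:balanced}. Using \eqref{eq:direction} with $v=\rho$, and \eqref{eq:contract} with $j=n$, we obtain
\[
|\ip{h'}{A_n^{-1}u}|\leq1+e^{-(\theta_1-\theta_2)J/2+o(J)}|u|_n .
\]
The vectors $h'\in H$ and $z'_n-z_n$ are bounded. So \eqref{eq:W} and Lemma~\ref{lem:dioph} give
\[
e^{-(d+4)\eta J}|W|\leq|\ip{h'}{W}|\leq C+e^{-(\theta_1-\theta_2)J/2+o(J)}|W| .
\]
By \eqref{eq:eta}, for large $J$ the last term is at most half of the left-hand side. Thus $|W|$, and with it $|u|_n$, is $O(e^{(d+4)\eta J})$. Inserting this bound in \eqref{eq:contract} and using \eqref{eq:eta} again finishes the proof.
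\end{proof}

A single sparse phase already restricts the positions of the four points in their towers.

\begin{lemma}\label{lem:positions}
For every large $J$ there is a set $\Xi_J\subseteq\R$, which is a union of at most $e^{(d+3)\eta J}$ intervals of length $1$, with the following property. If four segments are $J$-balanced and their final phase is $J$-sparse, then $\alt\ip{\rho}{P_J(x_i)}\in\Xi_J$.
\end{lemma}

\begin{proof}
Let $z$ be the final phase and $P=\alt P_J(x_i)$. By Lemma~\ref{lem:F}, the vector
\[
u=q\Big(\Pi^+P+\Pi^+U+\alt f_J(x_i)\Big)
\]
is a lift of $z$. By the same lemma, \eqref{eq:prefixbound} and \eqref{eq:balanced}, we have $|u|_J\leq e^{\eta J/2+o(J)}$. So $w=A_J^{-1}u-z_J\in\Lambda$ satisfies $|w|\leq e^{\eta J}$, and \eqref{eq:expansion} gives
\[
u=z_0+\sum_{0\leq j<J}A_jv_j(z)+A_Jw\qquad\text{in } V .
\]
Apply the linear form $v\mapsto\ip{\rho}{\Pi^+v}$ to both sides. On the left we get $q\ip{\rho}{P}$, up to an error of at most $e^{\eta J/2+o(J)}$. On the right, $z_0$ contributes a bounded amount. By Lemma~\ref{lem:count}, the remaining terms take at most $Ce^{(d+1)\eta J}$ values. The conclusion follows.
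\end{proof}

\section{Matchings in Cartesian powers}\label{sec:matchings}

We now combine the two previous sections. For $\ell\geq0$, let $\sQ_\ell$ be the partition of $X^\rho$ obtained by cutting the rectangle over each floor of $\sP^{(\ell)}$ into $2^\ell$ horizontal strips of equal height. These partitions increase and generate the $\sigma$-algebra.

\subsection{Propagation of sparseness}
We need to know that a typical point of a set sees gaps of that set at few scales.

\begin{lemma}\label{lem:holes}
Let $E\subseteq[0,N]$ be measurable, $K\geq1$ and $0<\kappa<1$. Let $O_j$ be the set of $t\in E$ such that $[t,t+KL_j]$ contains an open interval of length $\kappa L_j/2$ disjoint from $E$. Then
\[
\sum_{j\geq0,\ L_j\leq N}|O_j|\leq CKN/\kappa,
\]
where $C$ depends only on $Y$.
\end{lemma}

\begin{proof}
Let $G_j=\{s\in\R:\kappa L_j/8\leq\dist(s,E)\leq\kappa L_j/4\}$. If $t\in O_j$, the $1$-Lipschitz function $\dist(\cdot,E)$ vanishes at $t$ and reaches the value $\kappa L_j/4$ in $[t,t+KL_j]$. So $|G_j\cap[t,t+KL_j]|\geq\kappa L_j/8$. Integrating over $t\in O_j$ gives $|O_j|\leq8K|G_j|/\kappa$. The sets $G_j$ with $L_j\leq N$ lie in $[-N,2N]$, and they have bounded overlap because $\inf L>1$.
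\end{proof}

For $\xi_i\in X^\rho$, we denote by $x_i(t)$ the base point of $\varphi^\rho_t\xi_i$. Given $\Sigma\subseteq I^2$, we say that $(\xi_1,\xi_2)$ is \emph{$(\Sigma,N)$-typical} if $(x_1(t),x_2(t))\in\Sigma$ for a set of $t\in[0,N]$ of measure at least $9N/10$.

\begin{proposition}\label{prop:main}
For every $\beta_0>0$ there exist $\Sigma\subseteq I^2$ of measure larger than $1-\beta_0$, $\ell\in\N$ and $\varepsilon>0$ such that the following holds. For every large $N$ there is an integer $J=J(N)$, with
\[
L_J\leq N\leq e^{(\theta_1+\eta/3)J},
\]
such that, whenever $\psi\colon D\to D'$ is an $(\varepsilon,\sQ_\ell\times\sQ_\ell,N)$-matching for $\varphi^\rho\times\varphi^\rho$ between two $(\Sigma,N)$-typical pairs $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$, the phase
\[
Z(t)=Z\big(x_1(t),x_2(t),x_3(\psi(t)),x_4(\psi(t))\big)
\]
is $J$-sparse for some $t\in D$.
\end{proposition}

\begin{proof}
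Put $c=\eta/(4\theta_1)$ and $\beta=\min(\beta_0,\delta c/20)$. Choose $M_0\geq1$ such that the set of levels $j$ with $\|A(\cR^jy)\|>M_0$ has density smaller than $\beta$, and let $\omega=\omega_0/(3M_0)$. Take $K,\kappa,j_0$ and $\Sigma$ from Proposition~\ref{prop:recover}, and choose $\varepsilon$ with $\sqrt\varepsilon\leq\kappa/(100K)$. The integer $\ell$ will be large in terms of all these constants. Define
\[
J_0=\lfloor\ell/2\rfloor,\qquad J_{m+1}=\lceil(1+c)J_m\rceil .
\]
For $\ell$ large we have $J_0\geq j_0$ and, for all $m$,
\begin{equation}\label{eq:scales}
J_{m+1}<2J_m,\qquad (K+1)L_{J_{m+1}}\leq e^{(\theta_1+\eta/3)J_m}.
\end{equation}
Let $J(N)=J_{m_*}$, where $m_*$ is the largest index such that $L_{J_{m_*}}\leq N$. The required bounds on $N$ follow from \eqref{eq:scales}.

Let $\psi$ be a matching as in the statement. Call $t\in D$ \emph{regular} if $[0,N]\setminus D$ occupies a proportion at most $\sqrt\varepsilon$ of every interval with left endpoint $t$, and $[0,N]\setminus D'$ occupies a proportion at most $\sqrt\varepsilon$ of every interval with left endpoint $\psi(t)$. By the one-sided Hardy-Littlewood maximal inequality, the times in $D$ that are not regular have measure at most $3\sqrt\varepsilon N$. For $t\leq t'$ in $D$, the map $\psi$ sends $D\cap[t,t']$ onto $D'\cap[\psi(t),\psi(t')]$. So, if $t$ is regular,
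\begin{equation}\label{eq:regular}
|\psi(t')-\psi(t)-(t'-t)|\leq3\sqrt\varepsilon\,(t'-t).
\end{equation}

Let $E_0$ be the set of regular times $t$ such that $(x_1(t),x_2(t))$ and $(x_3(\psi(t)),x_4(\psi(t)))$ both belong to $\Sigma$. Then $|E_0|\geq N/2$. Define inductively
\[
E_{m+1}=\{t\in E_m: Z(t)\text{ is }J_{m+1}\text{-sparse}\}.
\]

\medskip
\noindent\underline{Claim 1:} $Z(t)$ is $J_0$-sparse for every $t\in D$.

The points $x_1(t)$ and $x_3(\psi(t))$ lie in the same floor of $\sP^{(\ell)}$, so $P_\ell$ takes the same value on them. The same is true of $x_2(t)$ and $x_4(\psi(t))$. By Lemma~\ref{lem:F}, $|Z(t)|_j\leq e^{-\theta_g\ell/2+o(\ell)}$ for $j\leq J_0$. In this range $\|A(\cR^jy)\|\leq e^{o(\ell)}$. So, for $\ell$ large, \eqref{eq:zerodigit} shows that the first $J_0$ digits of $Z(t)$ vanish.

\medskip
Thus $Z(t)$ is $J_m$-sparse for all $m\geq 0$ and all $t\in E_m$. Fix $m<m_*$, and let $O_j$ be the sets of Lemma~\ref{lem:holes} for $E=E_m$. For $t\in E_m$, call a level $j\in[J_m,J_{m+1}]$ \emph{active} if $|Z(t)|_j>\omega$ and $j$ is exceptional for neither $(x_1(t),x_2(t))$ nor $(x_3(\psi(t)),x_4(\psi(t)))$.

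\medskip
\noindent\underline{Claim 2:} Every $t\in E_m\setminus E_{m+1}$ has at least $\delta cJ_m/4$ active levels.

Indeed, $Z(t)$ has more than $\delta(J_{m+1}-J_m)\geq\delta cJ_m$ nonzero digits at levels $j\in[J_m,J_{m+1})$. At most $2\beta J_m$ of these levels satisfy $\|A(\cR^jy)\|>M_0$. For each of the others, \eqref{eq:zerodigit} gives $|Z(t)|_j>\omega$ or $|Z(t)|_{j+1}>\omega$. Each of the two pairs has at most $2\beta J_m$ exceptional levels in $[0,J_{m+1}]$. So the number of active levels is at least $(\delta c/2-5\beta)J_m\geq\delta cJ_m/4$.

\medskip
\noindent\underline{Claim 3:} If $j$ is active for $t\in E_m$, then $t\in O_j$.

Suppose that $t\notin O_j$, and let $s\in[0,KL_j]$. There is $t'\in E_m\cap[t,t+KL_j]$ with $|t'-t-s|\leq\kappa L_j/2$. Let $n_1,n_2$ be the numbers of times that the orbits of $\xi_1,\xi_2$ cross the roof between $t$ and $t'$. Let $n_3,n_4$ be the corresponding numbers for $\xi_3,\xi_4$ between $\psi(t)$ and $\psi(t')$. By \eqref{eq:time} and \eqref{eq:regular},
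\[
|n_i-s|\leq\kappa L_j/2+3\sqrt\varepsilon KL_j+o(L_j)\leq\kappa L_j .
\]
Consider the segments of lengths $n_1,\dots,n_4$ that start at $x_1(t)$, $x_2(t)$, $x_3(\psi(t))$ and $x_4(\psi(t))$. The first two come from flow segments of the same duration, and so do the last two. Hence $|\ip{\rho}{U}|\leq4\|\rho\|$ by \eqref{eq:time}, and the segments are $J_m$-balanced by \eqref{eq:scales}. Their initial and final phases are $Z(t)$ and $Z(t')$, which are $J_m$-sparse. Proposition~\ref{prop:cancel} gives
\[
|\Pi^+U|_j\leq e^{-\theta_gJ_m/4}\leq\kappa .
\]
As $s$ was arbitrary, Proposition~\ref{prop:recover} gives $|Z(t)|_j\leq\omega$. This contradicts the fact that $j$ is active.

\medskip
Claims 2 and 3 and Lemma~\ref{lem:holes} imply that
\[
\frac{\delta cJ_m}{4}\,|E_m\setminus E_{m+1}|\leq\sum_{j=J_m}^{J_{m+1}}|O_j|\leq\frac{CKN}{\kappa}.
\]
Since $\sum_m1/J_m\leq(1+1/c)/J_0$, for $\ell$ large we get $\sum_{m<m_*}|E_m\setminus E_{m+1}|\leq N/4$. Therefore $E_{m_*}$ is not empty. None of the conditions imposed on $\ell$ depends on $N$, on the four points or on $\psi$, so the proof is complete.
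\end{proof}

\subsection{Computation of the invariant}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
By Theorem~\ref{thm:AF} we may assume that $T$ is weakly mixing. We consider the flow $(\varphi^\rho)^{\times r}$ on $(X^\rho)^r$ with one of two invariant measures $\mu$. For Theorem~\ref{thm:B}, the flow $\varphi^\rho$ is weakly mixing and $\mu$ is the product measure. For Theorem~\ref{thm:A}, we take $\rho=(1,\dots,1)$, and $\mu$ is the Lebesgue measure on the set of points $((x_1,s),\dots,(x_r,s))$. This gives the suspension of $T^{\times r}$ with roof $1$.

In both cases $\mu$ is ergodic, each coordinate is distributed according to the area, and the joint law of any $k$ of the base points has density at most $\|\rho\|^k$. Let $\sQ_\ell^r$ denote the product partition.

\medskip
\noindent\underline{Upper bound.} Fix $\ell$ and $\varepsilon$. For $N$ large, let $j\geq\ell$ be the least level with $L_j\geq N\log N$, so that $L_j=N^{1+o(1)}$. View $X^\rho$ as the union of $d$ flow towers over $[0,1/L_j)$, whose heights are comparable to $L_j$. The set of points that have a coordinate reaching the top of its tower by time $N$ has measure $O(N/L_j)=o(1)$. We discard this set.

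For a remaining point, let $u_1,\dots,u_r$ be the heights of its coordinates in their towers. Fix a small $\zeta>0$. We divide the points into cells according to the $r$ towers, the integer part of $4u_1/(\varepsilon N)$, and the integer parts of $(u_i-u_1)/\zeta$ for $2\leq i\leq r$. The number of cells is $O(L_j^r/N)=N^{r-1+o(1)}$.

Take two points of one cell, with heights $(u_i)$ and $(u_i')$, and put $\psi(t)=t+u_1-u_1'$. This is a translation by at most $\varepsilon N/4$. When $t$ and $\psi(t)$ are in $[0,N]$, the corresponding coordinates at these times are in the same tower, at heights that differ by at most $\zeta$. Along a tower, the atom of $\sQ_\ell$ depends only on the height, and it changes at heights that are at least $2^{-\ell}\min_a\rho_a$ apart. So, if $\zeta$ is small in terms of $\varepsilon,\ell,r$ and $\rho$, the two points are $(\varepsilon,\sQ_\ell^r,N)$-matchable. Thus $\cK_N(\varepsilon,\sQ_\ell^r)\leq N^{r-1+o(1)}$, and Theorem~\ref{thm:ratner} gives $\kak\leq r-1$.

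\medskip
\noindent\underline{Lower bound.} We may assume that $r\geq2$. Apply Proposition~\ref{prop:main} with $\beta_0=1/(20r\|\rho\|^2)$, take $N$ large and put $J=J(N)$. Let $G$ be the set of $(\xi_1,\dots,\xi_r)$ such that $(\xi_1,\xi_i)$ is $(\Sigma,N)$-typical for every $2\leq i\leq r$. By invariance of $\mu$ and Markov's inequality, $\mu(G)\geq1/2$.

Let $B$ be an $(\varepsilon/5,\sQ_\ell^r,N)$-ball that meets $G$. Fix $(\xi_1',\dots,\xi_r')\in B\cap G$, with base points $x_1',\dots,x_r'$. Let $(\xi_1,\dots,\xi_r)\in B\cap G$ have base points $x_1,\dots,x_r$, and let $2\leq i\leq r$. The pairs $(\xi_1,\xi_i)$ and $(\xi_1',\xi_i')$ are typical and admit an $(\varepsilon,\sQ_\ell\times\sQ_\ell,N)$-matching $\psi$. So there is a time $t$ at which their phase is $J$-sparse.

Consider the four segments of $T$-orbits followed by the first pair during $[0,t]$ and by the second pair during $[0,\psi(t)]$. Their lengths are $O(N)$, so they are $J$-balanced by \eqref{eq:time} and the upper bound on $N$. Lemma~\ref{lem:positions} yields
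\[
\ip{\rho}{P_J(x_1)-P_J(x_i)-P_J(x_1')+P_J(x_i')}\in\Xi_J .
\]
The function $\ip{\rho}{P_J(\cdot)}$ increases by at least $\min_a\rho_a$ from one floor of a tower to the next. Hence the set where it lies in a given interval of length $1$ has measure $O(1/L_J)$. Once $x_1$ is given, each of $x_2,\dots,x_r$ is therefore confined to a set of measure $O(e^{(d+3)\eta J}/L_J)$. It follows that
\[
\mu(B\cap G)\leq e^{-(r-1)(\theta_1-(d+4)\eta)J}.
\]

Any family of balls whose union has measure larger than $1-\varepsilon/5$ covers a part of $G$ of measure at least $1/4$. Since $\log N\leq(\theta_1+\eta)J$, we conclude that
\[
\kak\geq\liminf_{N\to\infty}\frac{\log\cK_N(\varepsilon/5,\sQ_\ell^r)}{\log N}\geq(r-1)\,\frac{\theta_1-(d+4)\eta}{\theta_1+\eta}.
\]
Letting $\eta\to0$ gives $\kak=r-1$.

\medskip
The Cartesian powers of $T$ have zero entropy, so the last assertions of Theorem~\ref{thm:A} follow from Theorem~\ref{thm:ratner}. For the last assertion of Theorem~\ref{thm:B}, recall that zippered rectangles parametrize almost every translation surface of a stratum, and that the Masur-Veech measure is in the Lebesgue class in these coordinates \cite{Veech82,Viana}. The vertical flow is the special flow $\varphi^h$, which is almost surely weakly mixing by Theorem~\ref{thm:AF}.
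\end{proof}

Systems of finite rank or of local rank one are loosely Bernoulli \cite{ORW,Ferenczi}, and so are ergodic interval exchanges \cite{KS}. Since the property passes to factors, we obtain the following consequence.

\begin{corollary}
For almost every interval exchange transformation $T$ of genus at least two, $T\times T$ is not a factor of an ergodic system of finite rank, of a system of local rank one, or of an ergodic interval exchange transformation.
\end{corollary}

\section{Open questions}\label{sec:questions}

We close with three cases that the method does not cover.

\textbf{Genus one:} A typical exchange of three intervals is weakly mixing, but its renormalization cocycle has only one positive exponent, and Section~\ref{sec:phase} does not apply. What is Ratner's invariant of its Cartesian powers?

\textbf{Individual surfaces:} Lemma~\ref{lem:dioph} uses the absolute continuity of the heights given the lengths. Does the conclusion of Theorem~\ref{thm:B} hold in almost every direction on a non-arithmetic Veech surface? Does it hold for weakly mixing flows along the invariant foliations of pseudo-Anosov maps?

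\textbf{Finer invariants:} The value $\kak(T\times T)=1$ depends neither on the permutation nor on the Lyapunov exponents. Are the squares of two independently chosen interval exchanges of genus at least two almost surely Kakutani inequivalent?

\end{document}
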